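\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\DS{\mathcal{DS}}

\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}

\begin{document}
\title{Dominated splitting generically implies robust ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that robust ergodicity holds on a $C^1$ open and dense subset of the conservative diffeomorphisms with a dominated splitting, in every dimension. This confirms a conjecture of Avila, Crovisier and Wilkinson. It also shows that every robustly transitive conservative diffeomorphism is approximated by robustly ergodic ones, as asked by Tahzibi. The main step is that strong unstable leaves of a generic conservative diffeomorphism are dense, whatever the dimension of the center.
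\end{abstract}

\section*{Introduction}

An ergodic conservative diffeomorphism is transitive, and the converse fails. Our subject is what remains of the converse when both properties are required to survive perturbation.

Let $M$ be a closed connected manifold of dimension $d\geq 2$ with a smooth volume $m$ of total mass one. We denote by $\diff^1_m(M)$ the space of $C^1$ diffeomorphisms preserving $m$, and put $\diff^{1+}_m(M)=\bigcup_{\alpha>0}\diff^{1+\alpha}_m(M)$. The topology is always the $C^1$ topology.

\begin{defi}
A map $f\in\diff^1_m(M)$ is robustly transitive if all diffeomorphisms near $f$ are transitive. It is robustly (or stably) ergodic if all $g\in\diff^{1+}_m(M)$ near $f$ are ergodic for $m$.
\end{defi}

Write ${\bf m}(A)=\|A^{-1}\|^{-1}$. A continuous invariant splitting $TM=E\oplus F$ into nontrivial bundles is \emph{dominated} if, for some $N\geq1$,
$$ {\bf m}(Df^N|E_x)>\|Df^N|F_x\|\qquad\text{for all }x\in M. $$
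The conservative diffeomorphisms with such a splitting form an open set $\DS^1_m(M)$. By Bonatti, D\'\i az and Pujals \cite{BDP} it contains the robustly transitive ones. Domination is also necessary for robust ergodicity, see \cite{BDP,AM} and \cite[Section 2.2]{ACW2}. The following problems concern the opposite direction.

\begin{question}[Tahzibi \cite{Ta}]\label{q1}
Is every robustly transitive $f\in\diff^1_m(M)$ a limit of robustly ergodic diffeomorphisms?
\end{question}

\begin{question}[conjectured in \cite{ACW2}]\label{q2}
For $r>1$, do robust ergodicity and the existence of a dominated splitting define subsets of $\diff^r_m(M)$ with the same $C^1$ closure?
\end{question}

Tahzibi \cite{Ta} considered open sets of transitive partially hyperbolic maps of a three-manifold with nonzero central exponent. He showed that a generic element is \emph{almost robustly ergodic}: nearby $C^{1+}$ maps have an ergodic component of measure close to one. After the works \cite{AB,RH}, Avila, Crovisier and Wilkinson \cite{ACW1} proved that a generic element of $\DS^1_m(M)$ is ergodic with nonzero exponents. These results allow nearby smooth maps to have small additional ergodic components.

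Such components have been excluded, on an open and dense set, when there are both a uniformly expanded and a uniformly contracted bundle. This was done in \cite{BMVW} and \cite{RRTU} for centers of dimension one and two, and in \cite{ACW2} for any center. Without the two uniform bundles, the results we know require further hypotheses, even in dimension three: chain-hyperbolicity in \cite{Ob}, or a minimal expanding foliation in \cite{NR}. See also \cite{An,NOR}.

We first show that minimality need not be assumed.

\begin{defi}
Let $TM=E\oplus F$ be dominated. An unstable lamination is a nonempty compact invariant set $K$ on which $E$ is uniformly expanded, and which contains the strong unstable manifold tangent to $E$ of each of its points. These manifolds are its leaves.
\end{defi}

\begin{ttt}\label{minimal}
For $f$ in a residual subset of $\DS^1_m(M)$ and every dominated splitting $E\oplus F$ of $f$, each leaf of each unstable lamination is dense in $M$. In particular, if $E$ is uniformly expanded on $M$, the foliation tangent to $E$ is minimal.
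\end{ttt}

For splittings $E^u\oplus E^c\oplus E^s$ with $\dim E^c=1$, generic minimality of the strong foliations is due to Crovisier and Potrie \cite{CP}, who build on \cite{ACW3} and also obtain robust statements. Our method is different. The main result needs no uniform bundle.

\begin{ttt}\label{main}
There is an open and dense subset $\cU$ of $\DS^1_m(M)$ such that every $g\in\cU\cap\diff^{1+}_m(M)$ is ergodic. Moreover $g$ has no zero Lyapunov exponent and is Bernoulli.
\end{ttt}

\begin{cor}\label{answers}
Robustly ergodic diffeomorphisms are open and dense among robustly transitive conservative ones. Questions \ref{q1} and \ref{q2} have positive answers.
\end{cor}

So in Tahzibi's theorem one may delete ``almost'', replace ``residual'' by ``open and dense'', and keep domination as the only hypothesis. One cannot take $\cU=\DS^1_m(M)$, as the product of an Anosov map with the identity shows. We do not decide whether \emph{every} robustly transitive conservative map is robustly ergodic, which is also asked in \cite{Ta}.

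To prove Theorem \ref{minimal} we compose $f$ with independent random perturbations at a small scale $\rho$. Averages of a test function along unstable leaves then evolve nearly as under a Markov operator, with an error much smaller than $\rho$. This operator preserves $m$, so the isoperimetric inequality gives a gain of order almost $\rho$ at each step. The gain exceeds the error, and a function supported in a small ball invades the whole manifold.

Random perturbations combined with a union bound go back to Moreira and Yoccoz \cite{MY}. Our recursion for test functions imitates a Fisher--KPP front with a cutoff, as in \cite{BD}. The final deduction of ergodicity follows the scheme of \cite{RRTU,ACW2}, with Proposition \ref{cross} below in place of accessibility and blenders.

\section{Preliminary}

Let $g\in\diff^{1+}_m(M)$. For almost every $x$, the points whose forward (backward) orbit approaches that of $x$ exponentially fast form the Pesin manifold $W^s(x)$ (respectively $W^u(x)$). If all powers of $g$ are ergodic and no Lyapunov exponent vanishes, then $g$ is Bernoulli \cite{Pe}.

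For a hyperbolic fixed point $p$, let $\Lambda^u(p)$ be the set of regular points $x$ such that $W^u(x)$ meets $W^s(p)$ transversally, that is, at a point where the two tangent spaces span $TM$. Define $\Lambda^s(p)$ symmetrically.

\begin{ttt}[{\cite[Theorem A]{RRTU}}]\label{criterion}
If $\Lambda^u(p)$ and $\Lambda^s(p)$ have positive measure, they coincide mod $0$, and on this set $g$ is ergodic with nonzero exponents.
\end{ttt}

Now let $T$ be a $C^1$ diffeomorphism with a splitting $E\oplus F$ which is dominated with $N=1$. We write
$$\chi^+(x)=\log{\bf m}(DT|E_x),\qquad \chi^-(x)=\log\|DT|F_x\|,$$
$$S_n\phi=\sum_{0\le i<n}\phi\circ T^i,\qquad S^*_n\phi=\sum_{1\le i\le n}\phi\circ T^{-i}.$$
For small $r$, an \emph{$E$-disk} of radius $r$ centered at $x$ is a disk everywhere tangent to $E$ of the form $\exp_x(\operatorname{graph}\gamma)$, where $\gamma:\{u\in E_x:|u|\le r\}\to F_x$ is $C^1$ and $\gamma(0)=0$. By Arzel\`a--Ascoli, these disks form a compact set in the $C^1$ topology. Similarly, disks for diffeomorphisms $T_i\to T$ subconverge to disks for $T$. We define $F$-disks in the same way.

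We use three standard facts, valid for each $c>0$. For the first two see \cite[Section 2]{ABV}, \cite[Theorem 5.5]{HPS} and \cite[Section 8]{ABC}. The third is Liao's closing lemma \cite[Theorem 1.1]{Ga}.

\begin{itemize}
\item[(D1)] Let $r$ be small, and let $y$ lie in an $E$-disk $\Delta$, at distance more than $2re^{-cn}$ from $\partial\Delta$. Suppose $S_j^*\chi^+(T^ny)\geq 2cj$ for $1\le j\le n$. Then $T^n(\operatorname{int}\Delta)$ contains an $E$-disk $\Delta'$ of radius $r$ centered at $T^ny$. For $1\le j\le n$, the set $T^{-j}\Delta'$ lies within $2re^{-cj}$ of $T^{n-j}y$, and $S^*_j\chi^+>cj$ on $\Delta'$.

\item[(D2)] For $A\geq0$ there is $r>0$ such that every $x$ with $S_j\chi^-(x)\le A-cj$ for all $j\geq1$ is the center of an $F$-disk of radius $r$ which is exponentially contracted by forward iteration. This disk depends continuously on $x$. The same $r$ works for all diffeomorphisms near $T$.

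\item[(D3)] For $\epsilon>0$ there is $\zeta>0$ with the following property. Suppose $d(x,T^nx)<\zeta$, and $S_j\chi^-(x)\le-cj$ and $S^*_j\chi^+(T^nx)\geq cj$ for $1\le j\le n$. Then there is $q=T^nq$ with $d(T^iq,T^ix)<\epsilon$ for $0\le i\le n$.
\end{itemize}

Finally, suppose that $E$ is uniformly expanded on a compact invariant set $K$. An $E$-disk contained in $K$ is contracted in the past, so it lies in a strong unstable manifold \cite{HPS}. Since these manifolds are connected, we get:
\begin{itemize}
\item[(D4)] If $K'\subset K$ is closed and each of its points is the center of an $E$-disk contained in $K'$, then $K'$ is a union of strong unstable manifolds.
\end{itemize}

\section{Random perturbation of unstable laminations}

Let $f\in\diff^1_m(M)$ have a dominated splitting $E\oplus F$ with $\dim E=k$. For $g$ near $f$, unstable laminations refer to the continuation $E_g\oplus F_g$.

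\begin{pro}\label{perturb}
Let $Q\subset M$ be compact, and suppose that for some Riemannian metric
${\bf m}(Df|E)>\max\{1,\|Df|F\|\}$ on $Q$. Let $U\subset M$ be open and nonempty. Then there is $g\in\diff^1_m(M)$ arbitrarily near $f$ such that every leaf of every unstable lamination of $g$ contained in $Q$ meets $U$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{minimal}, assuming Proposition \ref{perturb}]
Fix $k$ and work in the open set of maps having a dominated splitting with $\dim E=k$. Such a splitting is unique. Let $N\geq1$, and let $U$ belong to a countable basis of $M$. Denote by $\cF(N,U)$ the set of $f$ having an unstable lamination on which $\|Df^{-N}|E\|\le1/2$, and one of whose leaves misses $U$. It suffices to show that $\cF(N,U)$ is closed with empty interior.

For closedness, take Hausdorff limits of the laminations and of the closures of the leaves, and apply (D4) to both limits.

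Let $K_f$ be the maximal invariant subset of $\{\|Df^{-N}|E\|\le1/2\}$. An adapted metric \cite{Go} satisfies the hypothesis of Proposition \ref{perturb} on $K_f$, hence on a compact neighborhood $Q$ of $K_f$. For $g$ near $f$ we have $K_g\subset Q$. So the proposition gives maps outside $\cF(N,U)$ arbitrarily near $f$.
\end{proof}

The rest of this section proves Proposition \ref{perturb}.

\paragraph{Constants and charts.}
Fix $1<\Lambda<L$ and a compact neighborhood $Q'$ of $Q$ such that $\|Df^{\pm1}\|<L$ on $M$ and ${\bf m}(Df|E)>\Lambda\max\{1,\|Df|F\|\}$ on $Q'$. Put
$$\kappa=\frac{\log\Lambda}{4\log L}<\frac14,\qquad \tau=\frac{\kappa\log\Lambda}{40}.$$
Identify $E_p$ and $F_p$ isometrically with $\RR^k$ and $\RR^{d-k}$, in a Borel way in $p$, and set $\Phi_p(u,v)=\exp_p(u+v)$.

By uniform continuity of $Df$, $E$ and $F$, there are $r>0$ and an arbitrarily small neighborhood $\cV$ of $f$ such that every $g\in\cV$ has $\|Dg^{\pm1}\|<L$ and satisfies (G1)--(G4) below. Charts are used on $|u|,|v|\le10Lr$.

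\begin{itemize}
\item[(G1)] For $p\in Q'$ there is $\mu_p\geq\Lambda$ as follows. Let $(u,v)$ be the difference of two points, and $(u',v')$ the difference of their images by $\Phi_{gp}^{-1}g\Phi_p$. Then
\begin{align}
|v|\le|u|\ &\Longrightarrow\ |v'|\le|u'|\ \text{ and }\ |u'|\geq\mu_p|u|,\label{cone}\\
u=0\ &\Longrightarrow\ |u'|+|v'|\le\Lambda^{-1}\mu_p|v|.\label{vertical}
\end{align}
(Take $\mu_p$ slightly below ${\bf m}(Df|E_p)$.)

\item[(G2)] $\log|\det Dg|E_g|$ varies by at most $\tau$ on sets of diameter at most $2r$.
\end{itemize}
For a leaf $W$ of an unstable lamination $K\subset Q$ of $g$, let $d_W$, $W_t(x)$ and $\vol$ denote its intrinsic distance, balls and volume. Integrals over subsets of leaves are taken for $\vol$.
\begin{itemize}
\item[(G3)] $g$ multiplies leaf distances by a factor between $\Lambda$ and $L$. If $d_W(y,y')\le2r$, then $d(y,y')\geq\Lambda^{-1/2}d_W(y,y')$.

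\item[(G4)] If $x\in K$ and $d(p,x)$ is less than a fixed small constant, the local leaf of $x$ is parametrized by $u\mapsto\Phi_p(u,\gamma(u))$, $|u|\le10Lr$. The map $\gamma$ is $1$-Lipschitz, and the parametrization is $2$-bi-Lipschitz for $d_W$.
\end{itemize}

The scale $\rho>0$ will be taken sufficiently small in every statement below. The letter $C$ denotes constants independent of $\rho$. We use three times:
$$s=\Big\lfloor\frac{|\log\rho|}{2\log L}\Big\rfloor,\qquad n=\Big\lceil\frac{10|\log\rho|}{\log\Lambda}\Big\rceil,\qquad \ell=\min\{i:\ \Lambda^{-i}L^{2n}\le\rho^{10}\}.$$
Thus $s\le n\le\ell\le Cn$, and
$$L^s\le\rho^{-1/2},\qquad\Lambda^{-s}\le C\rho^{2\kappa},\qquad\Lambda^{-n}\le\rho^{10},\qquad e^{\tau n}\le C\rho^{-\kappa/4}.$$
We also use three small numbers:
$$\beta=\rho^{1+\kappa},\qquad\delta=\rho^{1+2\kappa/3},\qquad\eta=\rho^{1+\kappa/3}.$$

\paragraph{The random diffeomorphism.}
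Fix a finite atlas of charts, with bounded derivatives and inverse derivatives, in which $m$ is Lebesgue measure. Let $\cB\subset M$ be a maximal $\rho$-separated set. To each $b\in\cB$ assign a chart containing a ball of fixed radius around $b$. In this chart, $B(b,4\rho)$ lies in the Euclidean ball of center $b$ and radius $C_0\rho$, for a constant $C_0$.

Choose smooth, compactly supported, divergence free vector fields $V_1,\dots,V_d$ on $\RR^d$ with $V_i=e_i$ on $\{|x|\le C_0\}$. For instance, take $V_i=\partial_j(x_j\vartheta)e_i-\partial_i(x_j\vartheta)e_j$, where $j\neq i$ and $\vartheta$ is a cutoff function. For $\xi$ in the unit ball of $\RR^d$, let $h_{b,\xi}$ be the time-one map of
$$x\longmapsto\epsilon\rho\sum_i\xi_iV_i\big((x-b)/\rho\big).$$
It preserves $m$, is supported in $B(b,C\rho)$, moves points by at most $C\epsilon\rho$, and is $C\epsilon$-close to the identity in the $C^1$ topology. Here $C$ is also independent of $\epsilon$. For small $\epsilon$, it is the translation by $\epsilon\rho\xi$ on $B(b,3\rho)$.

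For $\omega=(\omega_b)_{b\in\cB}$, let $h_\omega$ be the composition of the maps $h_{b,\omega_b}$ in a fixed order, and put $g_\omega=f\circ h_\omega$. Only boundedly many of the balls $B(b,C\rho)$ meet a given ball $B(x,\rho)$. If $\epsilon$ is small, it follows by induction that all partial compositions keep $x$ in $B(x,\rho/2)$, and that only these boundedly many factors act on $x$. So we can fix $\epsilon>0$, independent of $\rho$, such that:
\begin{itemize}
\item $g_\omega\in\cV$ for all $\omega$;
\item $g_\omega(x)$ depends only on the $\omega_b$ with $d(b,x)\le C_1\rho$, for a constant $C_1$.
\end{itemize}
From now on constants may depend on $\epsilon$.

Let the $\omega_b$ be independent, with density $\pi(\xi)$ proportional to $e^{-1/(1-|\xi|^2)}$ on the unit ball. Define
$$P\phi(x)=\EE\,\phi(g_\omega x).$$
Since every $g_\omega$ preserves $m$, we have $\int P\phi\,dm=\int\phi\,dm$.

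\begin{lem}\label{gradient}
If $\phi:M\to[0,1]$ is Borel, then $\psi=P\phi$ is $C^1$ and
$$|\nabla\psi|\le\rho^{-1-\kappa/6}\min\{\psi,1-\psi\}+\rho^{10d}.$$
\end{lem}

\begin{proof}
Fix $x_0$ and $b\in\cB$ with $d(b,x_0)\le\rho$. For $x$ near $x_0$ we have $g_\omega(x)=H_2(H_1(x)+\epsilon\rho\,\omega_b)$ in the chart of $b$, where $H_1,H_2$ do not depend on $\omega_b$ and $\|DH_1\|\le C$. The expectation of $\phi(g_\omega x)$ over $\omega_b$ is
$$(\epsilon\rho)^{-d}\int\phi(H_2y)\,\pi\Big(\frac{y-H_1x}{\epsilon\rho}\Big)\,dy.$$
Differentiating and averaging over the other variables gives
$$|\nabla\psi(x)|\le C\rho^{-1}\,\EE\big[\phi(g_\omega x)\,G\big],\qquad G=|\nabla\log\pi(\omega_b)|.$$
The event $G\le\rho^{-\kappa/7}$ contributes at most $\rho^{-\kappa/7}\psi(x)$ to this expectation. All moments of $G$ are finite, so the complement contributes less than any fixed power of $\rho$. Apply the same argument to $1-\phi$.
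\end{proof}

\paragraph{The test functions.}
Fix a nonzero Lipschitz function $\varphi_0:M\to[0,1]$ supported in $U$, independent of $\rho$. For $t\geq0$ define
$$\psi_t=P^n\varphi_t,\qquad w_t=\min\Big\{1,\frac{(\psi_t-\eta)_+}{\eta}\Big\},\qquad\varphi_{t+1}=\min\{1,\,2w_t\psi_t\}.$$
These functions are not random. By Lemma \ref{gradient}, $\psi_t$ is $\rho^{-3/2}$-Lipschitz. Hence $w_t$, $w_t\psi_t$ and $\varphi_t$ are $\rho^{-3}$-Lipschitz for all $t$.

\begin{lem}\label{front}
There is $t_0\le\rho^{-3}$ such that $\varphi_{t_0}\equiv1$.
\end{lem}

\begin{proof}
Put
$$e_t=\int(1-\varphi_t)\,dm=\int(1-\psi_t)\,dm,\qquad J_t=\int\min\{\psi_t,1-\psi_t\}\,dm.$$
At every point,
$$1-\varphi_{t+1}\le(1+8\eta)(1-\psi_t)-\min\{\psi_t,1-\psi_t\}.$$
Indeed, where $\psi_t\geq2\eta$ we have $\varphi_{t+1}=\psi_t+\min\{\psi_t,1-\psi_t\}$, and elsewhere the right side is at least $1$. So $e_{t+1}\le(1+8\eta)e_t-J_t$.

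The function $a\mapsto\min\{a,1-a\}$ is $1$-Lipschitz. The $L^1$ Poincar\'e inequality on the connected manifold $M$ and Lemma \ref{gradient} therefore give
$$\min\{e_t,1-e_t\}\le J_t+\int|\psi_t-(1-e_t)|\,dm\le C\rho^{-1-\kappa/6}J_t+C\rho^{10d}.$$
Note that $e_0<1$ does not depend on $\rho$. So while $\rho^{2d}\le e_t\le e_0$, we have $J_t\geq C^{-1}\rho^{1+\kappa/6}e_t$. Since $\eta=\rho^{1+\kappa/3}$, this gives $e_{t+1}\le(1-\rho^2)e_t$.

Hence $e_t<\rho^{2d}$ for some $t\le\rho^{-3}-1$. If $\psi_t<1/2$ at some point, its Lipschitz bound would give $e_t\geq C^{-1}\rho^{3d/2}$. So $\psi_t\geq1/2$ everywhere, and $\varphi_{t+1}\equiv1$.
\end{proof}

\paragraph{Model orbits.}
The operator $P^n$ resamples $\omega$ at each step, whereas $g_\omega^n$ does not. We compare the two on families of orbits each of which depends on few of the $\omega_b$.

Given $p\in M$ and $\omega$, put $p_i=g_\omega^{\ell+i}(p)$ for $-\ell\le i\le0$. Call $(p,\omega)$ \emph{admissible} if all these points lie in $Q'$. Let $\DD=\{u\in\RR^k:|u|\le3r\}$, with Lebesgue measure $du$.

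For an admissible pair and $u\in\DD$, there is exactly one $g_\omega$-orbit $(z_i)_{i\geq-\ell}$ such that
$$z_i=\Phi_{p_i}(u_i,v_i),\quad |v_i|\le|u_i|\le3r\quad(-\ell\le i\le0),\qquad v_{-\ell}=0,\qquad u_0=u.$$
Existence follows by applying the graph transform $\ell$ times to $\DD\times\{0\}$, using \eqref{cone}. Uniqueness follows by applying \eqref{cone} to the difference of two such orbits. We call $z_i=z_i(u)$ the \emph{model orbit}.

Partition $M$ into Borel \emph{cells}, one for each $b\in\cB$, each lying within distance $\rho$ of its point $b$. For a cell $R$, let $\cN(R)$ be the set of $b\in\cB$ within $C_1\rho$ of $R$. Write $\cN(x)=\cN(R)$ for $x\in R$. These sets have bounded cardinality, and each $b$ lies in boundedly many of them. So the cells can be divided into at most $C$ \emph{classes}, in each of which the sets $\cN(R)$ are pairwise disjoint.

For $s\le j<s+n$, the \emph{history} of $u$ is
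$$\cH_j(u)=\bigcup_{-\ell\le i<0}\cN(p_i)\ \cup\bigcup_{-\ell\le i<j}\cN(z_i(u)).$$
It has at most $Cn$ elements. The uniqueness of model orbits gives:
\begin{itemize}
\item[$(*)$] Changing $\omega$ outside $\cH_j(u)$ preserves admissibility, and changes neither the points $p_i$ nor the points $z_i(u)$ with $i\le j$.
\end{itemize}
Call $u$ \emph{fresh} at time $j$ if $\cN(z_j(u))\cap\cH_j(u)=\emptyset$. An admissible pair is \emph{spread} if, for all $s\le j<s+n$:
\begin{itemize}
\item for every cell $R$, the set $\{u:z_j(u)\in R\}$ has measure at most $\beta$;
\item the parameters which are not fresh at time $j$ have measure at most $n^2\beta$.
\end{itemize}

\begin{lem}\label{concentration}
Fix $p\in M$ and Borel functions $w,\varphi:M\to[0,1]$. For $\omega$ outside a set of probability at most $Cne^{-n^2}$, if $(p,\omega)$ is spread then
\begin{equation}\label{lower}
\int_\DD w(z_s)\,\varphi(z_{s+n})\,du\ \geq\ \frac12\int_\DD(w\,P^n\varphi)(z_s)\,du-n^9\beta.
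\end{equation}
\end{lem}

\begin{proof}
Fix $s\le j<s+n$ and a class $\cC$. Put $\theta=n^{-2}$, $\phi=P^{s+n-j-1}\varphi$, and
$$X(u)=w(z_s)\,\phi(z_{j+1}),\qquad Y(u)=w(z_s)\,P\phi(z_j).$$
For $I\subset\cC$ let $\cN(I)=\bigcup_{R\in I}\cN(R)$. For $R\in I$ let
$$A_R=\{u\in\DD:\ z_j(u)\in R,\ \ \cH_j(u)\cap\cN(I)=\emptyset\}.$$
We take $A_R$ to be empty if $(p,\omega)$ is not admissible, or if the set above has measure larger than $\beta$. Put $X_R=\int_{A_R}X\,du$ and $Y_R=\int_{A_R}Y\,du$.

Condition on the $\omega_b$ with $b\notin\cN(I)$. By $(*)$, this determines the sets $A_R$ and the points $z_i(u)$ for $u\in A_R$, $i\le j$. Then $Y_R$ is constant, and $X_R$ depends only on the $\omega_b$ with $b\in\cN(R)$. So the $X_R$ are conditionally independent, take values in $[0,\beta]$, and have conditional means $Y_R$. By convexity, the conditional mean of $e^{-\theta X_R/\beta}$ is at most
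$$1-(1-e^{-\theta})Y_R/\beta\le e^{-\theta(1-\theta)Y_R/\beta}.$$
Consequently
$$\EE\,e^{\theta Z_I/\beta}\le1,\qquad\text{where}\quad Z_I=\sum_{R\in I}\big((1-\theta)Y_R-X_R\big).$$

Now choose $I$ at random, independently of $\omega$, by keeping each cell of $\cC$ independently with probability $n^{-3}$. Let $\bar Z(\omega)$ be the mean of $Z_I$ over $I$. Jensen's inequality gives $\EE\,e^{\theta\bar Z/\beta}\le1$. So $\bar Z\le n^4\beta$ outside a set of $\omega$ of probability at most $e^{-n^2}$. We discard these sets for all $j$ and $\cC$.

Let $\omega$ be one of the remaining values, with $(p,\omega)$ spread. Then no $A_R$ has been replaced by the empty set. Consider $u$ such that $z_j(u)$ lies in a cell of $\cC$. The probability, over $I$, that $u\in\bigcup_{R\in I}A_R$ is at most $n^{-3}$. At most $Cn$ cells $R\in\cC$ have $\cN(R)\cap\cH_j(u)\neq\emptyset$. If $u$ is fresh, the cell of $z_j(u)$ is not among them, so the probability is at least $n^{-3}(1-n^{-3})^{Cn}$.

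Insert these bounds in $\bar Z\le n^4\beta$, multiply by $n^3$, and sum over the classes. The parameters which are not fresh contribute at most $n^2\beta$, so
$$\int_\DD X\,du\geq(1-Cn^{-2})\int_\DD Y\,du-Cn^7\beta.$$
The function $X$ for the index $j$ is the function $Y$ for the index $j+1$. Combining these $n$ inequalities gives \eqref{lower}.
\end{proof}

Take a $\rho L^{-\ell}$-dense set $\Gamma\subset M$ with at most $e^{Cn}$ points. We have $t_0\le e^{Cn}$, and $ne^{Cn-n^2}\to0$ as $\rho\to0$. So there is an $\omega$ for which the conclusion of Lemma \ref{concentration} holds for every $p\in\Gamma$ and every pair $(w_t,\varphi_t)$ with $t<t_0$. \emph{We fix this $\omega$ and show that $g=g_\omega$ satisfies Proposition \ref{perturb}.}

\paragraph{Estimates along leaves.}
Let $K\subset Q$ be an unstable lamination of $g$, let $x\in K$, and let $W$ be the leaf of $x$. Choose $p\in\Gamma$ within $\rho L^{-\ell}$ of $g^{-\ell}x$. Then $d(p_i,g^ix)\le\rho$ for $-\ell\le i\le0$, so $(p,\omega)$ is admissible. Let $\gamma_i$ describe the local leaf of $g^ix$ in the chart $\Phi_{p_i}$, as in (G4). Put
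$$y(u)=\Phi_{p_0}(u,\gamma_0(u)),\qquad D=y(\DD).$$
Then $W_r(x)\subset D\subset W$, and the image of $du$ is comparable to $\vol$ on $D$.

\begin{lem}\label{approx}
For $u\in\DD$, the distance $d(g^iy(u),z_i(u))$ is at most $C\rho^{10}$ if $-n\le i\le2n$, and at most $2\rho$ if $-\ell\le i<-n$.
\end{lem}

\begin{proof}
Let $a_i=|v_i-\gamma_i(u_i)|$. The point $(u_i,\gamma_i(u_i))$ is mapped into the graph of $\gamma_{i+1}$, which is $1$-Lipschitz. So \eqref{vertical} gives $a_{i+1}\le\Lambda^{-1}\mu_{p_i}a_i$, while \eqref{cone} gives $|u_{i+1}|\geq\mu_{p_i}|u_i|$. We also have $a_{-\ell}\le|u_{-\ell}|+C\rho L^{-\ell}$ and $\mu_{p_i}\le L$. Therefore
$$a_0\le\Lambda^{-\ell}(|u_0|+C\rho)\le C\rho^{10}L^{-2n},$$
which proves the first claim. For $i<-n$, both $d(z_i,p_i)$ and $d(g^iy(u),g^ix)$ are at most $C\Lambda^{-n}$, which proves the second.
\end{proof}

\begin{lem}\label{cover}
Let $0\le l\le n$. Let $\phi\geq0$ be a Borel function with $\int_{W_r(y)}\phi\le a$ for all $y\in g^lW$. Let $\chi:W\to[0,1]$ be continuous and vary by at most $\rho^6$ on leaf balls of radius $r\Lambda^{-l}$. Then
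$$\int_D\chi\cdot\phi\circ g^l\le C\rho^{-\kappa/4}\,a\,\Big(\int_D\chi+\rho^6+\Lambda^{-l}\Big).$$
\end{lem}

\begin{proof}
Take a maximal $r$-separated set $\{y_i\}$ in $g^lD$ for the leaf distance. The sets $D_i=g^{-l}W_r(y_i)$ cover $D$, and the sets $D_i'=g^{-l}W_{r/2}(y_i)$ are disjoint. Each $D_i$ lies in a leaf ball of radius $r\Lambda^{-l}$ centered in $D$.

By (G2) and (G3), the leaf Jacobian of $g^l$ varies on $D_i$ by a factor at most $e^{\tau l}\le C\rho^{-\kappa/4}$. Since $\vol W_{r/2}(y_i)\geq C^{-1}$, we get
$$\int_{D_i}\chi\cdot\phi\circ g^l\le C\rho^{-\kappa/4}\,a\int_{D_i'}(\chi+\rho^6).$$
Sum over $i$. By (G4), the part of $\bigcup D'_i$ outside $D$ has volume at most $C\Lambda^{-l}$.
\end{proof}

The next lemma explains the waiting time $s$. It makes the mass of a cell much smaller than $\rho$, even when the leaves are curves.

\begin{lem}\label{spread}
The pair $(p,\omega)$ is spread.
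\end{lem}

\begin{proof}
Fix a constant $C_2$. Let $Z$ be a set of one of the forms
$$\{y\in K:\ d(y,q)\le C_2\rho\},\qquad\{y\in K:\ d(y,g^{-e}y)\le C_2\rho\},$$
where $q\in M$ and $e\geq1$ is an integer. Let $y,y'\in Z$ lie in one leaf, put $a_l=d_W(g^{-l}y,g^{-l}y')$, and suppose $a_s\le2r$. For both forms of $Z$ and $0\le l\le s$,
$$d(g^{-l}y,g^{-l}y')\le2C_2\rho L^l+\Lambda^{-1}a_l.$$
For the second form, this is the triangle inequality through $g^{-l-e}y$ and $g^{-l-e}y'$.

If $a_l\le2r$, the left side is at least $\Lambda^{-1/2}a_l$ by (G3). Then $a_l\le C\rho L^l\le C\rho^{1/2}$, and so $a_{l-1}\le La_l\le2r$. Descending from $l=s$ to $l=0$ we find $a_0\le C\rho$. Hence
$$a_s\le C\rho\Lambda^{-s}\le C\rho^{1+2\kappa}.$$

Thus $g^{-s}Z$ meets every leaf ball of radius $r$ in a set of volume at most $C\rho^{1+2\kappa}$. Apply Lemma \ref{cover} to its indicator function, with $\chi=1$ and $l=j-s$. For $s\le j<s+n$ we obtain
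$$\operatorname{Leb}\{u\in\DD:\ g^jy(u)\in Z\}\le C\rho^{1+7\kappa/4}\le\beta.$$

Now take $C_2$ large and use Lemma \ref{approx}. If $z_j(u)$ lies in a given cell, then $g^jy(u)$ is within $C_2\rho$ of a given point. If $u$ is not fresh at time $j$, then $g^jy(u)$ is within $C_2\rho$ of some $p_i$, or of some $g^iy(u)$ with $-\ell\le i<j$. These are at most $Cn\le n^2$ conditions of the two forms above.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{perturb}]
Suppose that a leaf $W^*$ of an unstable lamination $K\subset Q$ of $g$ misses $U$. Put $W^t=g^{-s-tn}W^*$. We show by induction on $t\le t_0$ that
\begin{equation}\label{induction}
\int_{W_r(x)}\varphi_t\circ g^s\le\delta\qquad\text{for all }x\in W^t.
\end{equation}
For $t=0$ the integral vanishes. Assume \eqref{induction} for some $t<t_0$, and let $x\in W^{t+1}$. Choose $p$ and $D$ for $x$ as above, and put
$$\Theta=\int_D(w_t\psi_t)\circ g^s.$$
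By Lemma \ref{spread} and the choice of $\omega$, inequality \eqref{lower} holds for $(w_t,\varphi_t)$. By Lemma \ref{approx} and the Lipschitz bounds, replacing $z_i(u)$ by $g^iy(u)$ changes its two sides by at most $C\rho^7$. Thus
$$\Theta\le C\int_D(w_t\circ g^s)\,(\varphi_t\circ g^{s+n})+Cn^9\beta.$$

Apply Lemma \ref{cover} with $l=n$, $\phi=\varphi_t\circ g^s$, $a=\delta$ and $\chi=w_t\circ g^s$. This is allowed because $g^nW^{t+1}=W^t$ and $2r\Lambda^{-n}L^s\rho^{-3}\le\rho^6$. Since $w_t$ vanishes where $\psi_t\le\eta$, we have $\int_D\chi\le\Theta/\eta$. Hence
$$\Theta\le C\rho^{-\kappa/4}\,\frac{\delta}{\eta}\,\Theta+Cn^9\beta=C\rho^{\kappa/12}\,\Theta+Cn^9\beta.$$
So $\Theta\le Cn^9\beta\le\delta/2$. As $\varphi_{t+1}\le2w_t\psi_t$ and $W_r(x)\subset D$, this proves \eqref{induction} for $t+1$.

For $t=t_0$, Lemma \ref{front} turns \eqref{induction} into $\vol W_r(x)\le\delta$. This is false for small $\rho$.
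\end{proof}

\section{Dominated splitting and robust ergodicity}

We need two known generic properties.

\begin{ttt}\label{generic}
For $f$ in a residual subset of $\DS^1_m(M)$:
\begin{enumerate}
\item \cite[Theorem B]{ACW1} The volume is ergodic, and there is a dominated splitting $E\oplus F$ with positive Lyapunov exponents along $E$ and negative ones along $F$.
\item \cite[Theorem 4, applied to $M$]{AC} If $p,q$ are hyperbolic periodic points with the same stable dimension, then $W^u(q)\cap W^s(p)$ is dense in $M$.
\end{enumerate}
\end{ttt}

Let $\cR$ be the residual set of those $f$ for which both $f$ and $f^{-1}$ satisfy Theorems \ref{minimal} and \ref{generic}. Fix $f\in\cR$, with the splitting of item 1.

An ergodic hyperbolic measure whose splitting into unstable and stable spaces is dominated is approximated by hyperbolic periodic orbits of the same index \cite[Proposition 1.4]{Cr}. So $f$ has a hyperbolic periodic point $p$ of unstable dimension $\dim E$. By domination, the unstable and stable manifolds of any such point are everywhere tangent to $E$ and $F$. In particular, the intersections considered below are transverse.

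\begin{pro}\label{cross}
The interior of every $E$-disk meets $W^s(p)$, and the interior of every $F$-disk meets $W^u(p)$.
\end{pro}

\begin{proof}
By symmetry it suffices to treat $E$-disks. From a disk missing $W^s(p)$ we will build an unstable lamination missing $W^s(p)$.

Choose an iterate $T=f^N$ and $c>0$ such that $Tp=p$ and $\chi^+-\chi^-\geq4c$. Put $a=(\chi^++\chi^-)/2$, so that
$$\chi^+\geq a+2c,\qquad\chi^-\le a-2c.$$
Let $r$ be any radius so small that (D1) holds and $\chi^\pm$ vary by less than $c/4$ over distances at most $2r$. Call an $E$-disk of radius $r$ \emph{bad} if its interior misses $W^s(p)$. Transverse intersections persist, so the bad disks form a compact set. Suppose that it is not empty.

\medskip\noindent\emph{Step 1. In a bad disk $\Delta$, the points with $\sup_nS_na=\infty$ are dense.}

Otherwise, by Baire's theorem, there are $A$ and a nonempty open subset of $\operatorname{int}\Delta$ on which $S_na\le A$ for all $n$. By (D2), its points carry a continuous family of stable $F$-disks of fixed radius.

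The union of these disks contains an open set. Indeed, in a chart where $\Delta=\{v=0\}$, they are graphs $v\mapsto(u+\sigma_u(v),v)$, with $\sigma$ continuous and $\sigma_u(0)=0$. For small $(u',v)$, Brouwer's theorem solves $u=u'-\sigma_u(v)$.

Since $W^s(p)$ is dense, it meets one of these stable disks, and so contains its center. This is impossible, as $\Delta$ is bad.

\medskip\noindent\emph{Step 2. A minimal family of bad disks.}

For $E$-disks of radius $r$, call $\Delta'$ a \emph{successor} of $\Delta$ at time $n\geq1$ if $T^{-n}\Delta'\subset\operatorname{int}\Delta$ and $S^*_j\chi^+>cj$ on $\Delta'$ for $1\le j\le n$. This relation is transitive, and successors of bad disks are bad. It is also stable: if $\Delta'$ is centered at $T^ny$ and $(\Delta_i,y_i)\to(\Delta,y)$ with $y_i\in\Delta_i$, then for large $i$ the disk $\Delta_i$ has a successor at time $n$ centered at $T^ny_i$, and these successors converge to $\Delta'$.

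Call $n$ a \emph{record} for $y$ if $S_na(y)\geq S_ia(y)$ for $0\le i\le n$. In this case $S_j^*\chi^+(T^ny)\geq2cj$ for $1\le j\le n$. By (D1), every large record of a point $y\in\operatorname{int}\Delta$ gives a successor centered at $T^ny$. So every bad disk has a successor, by Step 1.

By Zorn's lemma, there is a minimal nonempty compact family $\cM$ of bad disks containing the successors of its members. The successors of any $\Delta\in\cM$ are dense in $\cM$, because by transitivity and stability their closure is again such a family.

\medskip\noindent\emph{Step 3. If $\Delta\in\cM$ and $y\in\operatorname{int}\Delta$, then $\sup_nS_na(y)=\infty$.}

Suppose that $A=\sup_{n\geq0}S_na(y)$ is finite. Fix $j$ with $S_ja(y)>A-c/2$, and let $0<\zeta<r$. By Step 2 and compactness, there is $n_0$ such that every disk of $\cM$ has a successor, at a time at most $n_0$, containing a point $y''$ with
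\begin{equation}\label{return}
d(T^iy'',T^iy)<\zeta\qquad(0\le i\le j).
\end{equation}

By Step 1, choose $y'\in\Delta$ very near $y$ with $\sup_nS_na(y')=\infty$ and $S_ja(y')>A-c/2$. Let $n$ be the first time with $S_na(y')>A+c/2$. It is a record, and $n\to\infty$ as $y'\to y$. Let $\Delta'\in\cM$ be the successor centered at $T^ny'$. Let $\Delta''$ be a successor of $\Delta'$, at a time $l\le n_0$, containing a point $y''$ as in \eqref{return}.

Consider the orbit segment of length $n+l$ from $x=T^{j-n-l}y''$ to $T^jy''$. By (D1), its first $n-j$ iterates stay within $2r$ of those of $T^jy'$, and $d(x,T^jy')\le2re^{-c(n-j)}$. So for $y'$ near enough to $y$, both ends of the segment lie within $\zeta$ of $T^jy$. We check the hypotheses of (D3) with the constant $c/2$.

For $1\le i<n-j$ we have $S_ia(T^jy')\le c$, hence
$$S_i\chi^-(x)\le c-2ci+ci/4\le-3ci/4.$$
At most $n_0+j+1$ further terms remain. So if $n$ is large, $S_i\chi^-(x)\le-ci/2$ for all $1\le i\le n+l$.

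For $1\le i\le j$ we have $S^*_ia(T^jy)\geq-c/2$, hence
$$S_i^*\chi^+(T^jy'')\geq-c/2+2ci-ci/4\geq ci.$$
The bound $S_i^*\chi^+(T^jy'')\geq ci$ persists for $j<i\le n+l$, because $\Delta''$ is a successor of $\Delta$ at time $n+l$.

Letting $\zeta\to0$, we get from (D3) periodic points $q$ arbitrarily near $T^jy$ such that $S_i\chi^-(q)\le-ci/4$ for all $i\geq1$, and $E$ is expanded over the period. They are hyperbolic, of the same index as $p$. By (D2), their stable disks have a fixed radius. So for one of them, $W^s(q)$ crosses $T^j(\operatorname{int}\Delta)$.

By Theorem \ref{generic} and the inclination lemma, $W^s(p)$ accumulates on compact parts of $W^s(q)$ in the $C^1$ topology. Hence $W^s(p)$ meets $T^j(\operatorname{int}\Delta)$, which contradicts the fact that $\Delta$ is bad.

\medskip\noindent\emph{Step 4. The lamination.}

For $\Delta\in\cM$, let $\frac12\Delta$ be the concentric disk of radius $r/2$. The union $K_0$ of these disks is compact and misses $W^s(p)$. By Steps 2 and 3, for every $y\in\frac12\Delta$ some $T^ny$ is the center of a successor of $\Delta$ at time $n$. By stability and compactness we may take $n\le n_1$, with $n_1$ independent of $\Delta$ and $y$. For this $n$ we have $T^ny\in K_0$ and $S_n\chi^+(y)>cn$.

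Therefore $K_1=\bigcup_{0\le i<n_1}T^iK_0$ satisfies $TK_1\subset K_1$, and $S_n\chi^+\geq cn-C$ on $K_1$ for all $n$. The set $K_2=\bigcap_{n\geq0}T^nK_1$ is nonempty, compact and $T$-invariant, and $E$ is uniformly expanded on it.

Let $x\in K_2$. Its backward orbit stays in $K_1$. So for arbitrarily large $n$, the point $T^{-n}x$ is the center of some $\Delta\in\cM$. By the expansion on $K_1$, the set $T^n(\frac12\Delta)\subset T^nK_1$ contains an $E$-disk of radius $r$ centered at $x$. A limit of these disks lies in $K_2$. By (D4), $K_2$ is a union of strong unstable manifolds.

Thus $\bigcup_{0\le i<N}f^iK_2$ is an unstable lamination of $f$. It has a leaf inside the compact set $K_2$, which does not contain $p$. This contradicts Theorem \ref{minimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that the conclusion holds in a neighborhood of each $f\in\cR$. The union of these neighborhoods is the required set $\cU$.

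Let $E\oplus F$ and $p$ be as above. By domination and the subadditive ergodic theorem, there are $c>0$ and a multiple $N$ of the period of $p$ such that, for $T=f^N$,
\begin{equation}\label{gaps}
\int\chi^+dm>c,\qquad\int\chi^-dm<-c,\qquad\min_M(\chi^+-\chi^-)>2c.
\end{equation}
These inequalities persist for $T=g^N$ with $g$ near $f$. Let $r$ be given by (D2), with $A=0$, for all these maps and their inverses.

Let $p_g$ be the continuation of $p$. For $g$ near $f$, every $E_g$-disk of radius $r$ meets $W^s(p_g)$ transversally. Otherwise, a sequence of counterexamples would subconverge to an $E$-disk of $f$. Its interior meets $W^s(p)$ transversally by Proposition \ref{cross}, and such an intersection persists. In the same way, every $F_g$-disk of radius $r$ meets $W^u(p_g)$ transversally.

Take $g\in\diff^{1+}_m(M)$ in this neighborhood, and put $T=g^N$. Let $\bar\chi^\pm$ be the Birkhoff averages of $\chi^\pm$ under $T$. Almost everywhere they are the same in the future and in the past. By \eqref{gaps}, the sets
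$$A^u=\{\bar\chi^+>c\},\qquad A^s=\{\bar\chi^-<-c\}$$
have positive measure, and their union has full measure.

For almost every $x\in A^u$, the sequence $S^*_j\chi^+(x)-cj$ tends to $+\infty$, so it has a minimum at some $j_0\geq0$. The point $x'=T^{-j_0}x$ satisfies $S_j^*\chi^+(x')\geq cj$ for all $j\geq1$. By (D2) for $T^{-1}$, the manifold $W^u(x')$ contains an $E_g$-disk of radius $r$. So $x'$, and hence $x$, belongs to $\Lambda^u(p_g)$. Symmetrically, $A^s\subset\Lambda^s(p_g)$ mod $0$.

By Theorem \ref{criterion}, the sets $\Lambda^u(p_g)$ and $\Lambda^s(p_g)$ coincide mod $0$. They therefore have full measure, and $T$ is ergodic with nonzero exponents. These sets do not change when $T$ is replaced by a positive power, so all powers of $T$ are ergodic. The same then holds for $g$, and $g$ is Bernoulli.
\end{proof}

\begin{proof}[Proof of Corollary \ref{answers}]
Robust ergodicity is an open property, and every element of $\cU$ has it. By \cite{BDP}, the robustly transitive conservative maps form an open subset of $\DS^1_m(M)$, so $\cU$ meets it in a dense set. This proves the first assertion and answers Question \ref{q1}.

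Smooth maps are dense in $\diff^1_m(M)$ by \cite{Av}. Hence, for every $r>1$, the set $\cU\cap\diff^r_m(M)$ is dense in $\DS^1_m(M)$. This is one inclusion in Question \ref{q2}. The other is the known necessity of domination, recalled in the introduction.
\end{proof}

\end{document}
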